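\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\TT}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\br}[2]{\langle #1,#2\rangle}
\newcommand{\nn}[1]{[\![#1]\!]}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title[Stochastic kinetic equations up to the boundary]{H\"older estimates up to the boundary for stochastic kinetic equations with rough transport noise}
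\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study kinetic Fokker-Planck equations driven by transport noise in velocity, with an influx boundary condition. The diffusion and noise coefficients are only bounded and measurable, and the noise need not be small. We prove that weak solutions are almost surely H\"older continuous in the interior and up to the whole boundary, grazing set included, with a deterministic exponent and with moment bounds. In convex domains, the estimates are uniform in the domain and in the velocity. With zero data, almost every path vanishes to infinite order at all incoming points simultaneously.

\medskip
\noindent\textbf{Stochastic kinetic equations.} Transport noise. Boundary regularity.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the pathwise regularity of solutions to
\begin{align}
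\mathrm df+v\cdot\nabla_xf\dd t&=\big(\dv_v(a\nabla_vf+F)+b\cdot\nabla_vf+G\big)\dd t+(\sigma^k\cdot\nabla_vf+h^k)\dd W^k, \label{e:main}\\
f_{|\gamma_-}&=g. \label{e:influx}
\end{align}
The position $x$ ranges over an open set $\Omega\subset\R^d$, the velocity is $v\in\R^d$, and $\gamma_-$ is the incoming boundary. The $W^k$, $k\in\mathbb N$, are independent Brownian motions for a complete right-continuous filtration $(\FF_t)$. Repeated indices are summed.

All coefficients are progressively measurable random fields. We assume that they are bounded and satisfy the stochastic parabolicity condition:
\begin{equation}\label{e:parabolic}
|a|+|b|+|\sigma|\leq\Lambda,\qquad a\xi\cdot\xi-\tfrac12\textstyle\sum_k(\sigma^k\cdot\xi)^2\geq\lambda|\xi|^2\quad\text{for all }\xi\in\R^d.
\end{equation}
Here $\lambda>0$, and sequences are measured in $\ell^2$. For the remaining terms we assume
\begin{equation}\label{e:lower}
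|F|+|G|+|h|\leq\Lambda|f|+S,
\end{equation}
where $S\geq0$ is a progressively measurable random field with bounded paths. We say that the equation is \emph{homogeneous} when $F$, $G$ and $h$ vanish.

Equations of this type appear in the filtering of Langevin dynamics, and for a gas driven by a random force that is white in time (see \cite{PPe,ZZ}, and \cite{PSS} for the Boltzmann equation). The regularity theory in \cite{PPe,ZZ} is set in the whole space and requires regular coefficients. In nonlinear problems, that regularity is not known in advance. Consider the Landau equation with a random force,
\[
\mathrm df+v\cdot\nabla_xf\dd t+E^k(x)\cdot\nabla_vf\circ\mathrm dW^k=\dv_v(A[f]\nabla_vf-B[f]f)\dd t.
\]
Its It\^o form is \eqref{e:main} with $a=A[f]+\frac12E^k\otimes E^k$. Our assumptions hold for any bounded measurable force, wherever $A[f]$ is uniformly elliptic and $A[f]$, $B[f]$ are bounded.

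Without noise, interior H\"older estimates for measurable coefficients were developed in \cite{PP,WZ,GIMV,GI}. Silvestre \cite{S} and Zhu \cite{Z} extended them to the boundary. Finer results near the grazing set, and other boundary conditions, are in \cite{RW,KW1,KW2}. The term $\sigma^k\cdot\nabla_vf\dd W^k$ scales exactly like the diffusion, so it cannot be treated as a perturbation of these results. For measurable $\sigma$, there is no smooth stochastic flow with which to remove it. We know of no estimate of De Giorgi type for \eqref{e:main} in the literature, even in the interior. Our goal is to prove such estimates, including at the boundary.

\subsection{Notation}

For $z=(t,x,v)$, the Galilean product and the kinetic dilations are
\[
z^1\circ z=(t^1+t,\,x^1+x+tv^1,\,v^1+v),\qquad D_rz=(r^2t,r^3x,rv).
\]
We set
\[
Q_r=(-r^2,0]\times B_{r^3}\times B_r,\qquad Q_r(z^1)=z^1\circ Q_r,\qquad \HH_r(z^1)=Q_r(z^1)\cap\{x\in\Omega\}.
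\]
Inside $Q_1(z^0)$, H\"older norms are taken in the frame moving with $z^0$. That is, $\|f\|_{C^\alpha}$ is the Euclidean H\"older norm of $z\mapsto f(z^0\circ z)$, and $\|f\|_{C^0}$ is the supremum norm. Up to the value of the exponent, this is equivalent to using the kinetic distance of \cite{S}.

The boundary $\partial\Omega$ is locally $C^{1,1}$, with outer normal $n$, and it may be empty. The sets $\gamma_-,\gamma_0,\gamma_+$ consist of the points with $x\in\partial\Omega$ at which $v\cdot n$ is negative, zero and positive. We fix $\kappa\geq0$ such that
\begin{equation}\label{e:kappa}
(x-x')\cdot n(x')\leq\kappa|x-x'|^2\qquad\text{for all }x\in\Omega,\ x'\in\partial\Omega.
\end{equation}
Every bounded $C^{1,1}$ domain admits such a $\kappa$, and for convex domains we take $\kappa=0$. We refer to $d,\lambda,\Lambda$ as \emph{the parameters}.

\subsection{Main results}

In the three theorems below, $z^0=(t^0,x^0,v^0)$ is any point and $f$ is a weak solution of \eqref{e:main}--\eqref{e:influx} in $\HH_1(z^0)$, in the sense of Definition \ref{d:sol}. The boundary value $g$ is the restriction of an adapted random field on $Q_1(z^0)$ with continuous paths. For $\beta\in[0,1]$, we measure the data by the random variable
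\[
Y_\beta=\|f\|_{L^2(\HH_1(z^0))}+\|S\|_{L^\infty(\HH_1(z^0))}+\|g\|_{C^\beta(Q_1(z^0))}.
\]
No moments are assumed for $Y_\beta$. We write $\E[X;\mathcal B]=\E[X\one_{\mathcal B}]$.

We begin with an upper bound.

\begin{theorem}\label{t:bound}
For all $p,N>0$,
\[
\E\big[\|f\|^p_{L^\infty(\HH_{1/2}(z^0))}\,;\,Y_0\leq N\big]\leq CN^p,
\]
where $C$ depends only on $p$ and the parameters.
\end{theorem}

The next theorem is our main result. It makes no distinction between interior, incoming, grazing and outgoing points.

\begin{theorem}\label{t:holder}
Let $\beta\in(0,1]$ and assume that $Y_\beta<\infty$ almost surely. There is $p_0$, depending only on $\beta$ and the parameters, with the following property. For every $p\geq p_0$, the solution has a version whose paths belong to $C^\alpha(\HH_{1/2}(z^0))$ with $\alpha=1/(3p)$, and
\[
\E\big[\|f\|^p_{C^\alpha(\HH_{1/2}(z^0))}\,;\,Y_\beta\leq N\big]\leq CN^p\qquad\text{for all }N>0.
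\]
Almost surely, its continuous extension equals $g$ on $\gamma_-\cap Q_{1/2}(z^0)$. The constant $C$ depends on $p$, $\beta$, the parameters, and an upper bound for $\kappa(1+|v^0|)^2$. In particular, for convex $\Omega$ it is independent of $\Omega$ and $z^0$.
\end{theorem}

Unconditional moment bounds follow. For $p\geq p_0$ and $\alpha=1/(12p)$, we have
\begin{equation}\label{e:moments}
\E\|f\|^p_{C^\alpha(\HH_{1/2}(z^0))}\leq C\big(\E Y_\beta^{2p}\big)^{1/2}.
\end{equation}
We do not know the best dependence of $\alpha$ on $p$. Specular reflection reduces to the interior case of Theorem \ref{t:holder}, as we show in Section \ref{s:specular}. We do not discuss diffuse reflection or the existence of solutions.

The last result says that the noise does not spoil the flatness of solutions at the incoming boundary.

\begin{theorem}\label{t:flat}
Assume that $g=0$ and $S=0$, and let $z^1\in\gamma_-\cap Q_{1/2}(z^0)$. For all $p,m,N>0$ and $r\leq1/40$,
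\[
\E\big[\|f\|^p_{L^\infty(\HH_r(z^1))}\,;\,Y_0\leq N\big]\leq CN^pr^m.
\]
The constant depends on $p$, $m$, the parameters, an upper bound for $\kappa(1+|v^0|)^2$, and a lower bound for $|v^1\cdot n(x^1)|$. Moreover, outside a single null event, $f$ vanishes to infinite order at every point of $\gamma_-\cap Q_{1/2}(z^0)$.
\end{theorem}

This is very different from the Dirichlet problem for parabolic equations with transport noise. There, Krylov \cite{K} found equations with constant coefficients whose H\"older exponent at the boundary is arbitrarily small.

\medskip

The closest stochastic results concern parabolic equations, which correspond to solutions of \eqref{e:main} independent of $x$. H\"older continuity without transport noise was proved in \cite{HWW}. For measurable transport noise, Dareiotis and Gerencs\'er \cite{DG1,DG2} obtained boundedness, a weak Harnack inequality, and almost sure continuity at each fixed point. Agresti, Sauerbrey and Veraar \cite{ASV} used stochastic flows to prove H\"older continuity, with a random exponent, when $\sigma\in C^{3+\delta}$. The boundary results of Gerencs\'er \cite{G} and Du \cite{Du} also require regular coefficients. The obstruction for measurable $\sigma$ is identified in \cite{ASV}: the available moment estimates are too weak to iterate over shrinking cylinders. For \eqref{e:main}, it comes together with the lack of diffusion in $x$ and with the change of type of the boundary at $\gamma_0$.

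Our proofs are built on two ideas from \cite{S}. The first is that a nonnegative subsolution which vanishes on $\gamma_-$ remains a subsolution when extended by zero, and that near $\gamma_-$ the exterior supplies a large zero set. We extend by zero both across $\partial\Omega$ and across stopping times. The second is that a subsolution living on a small fraction of a cylinder is small to infinite order. In \cite{S}, this is a statement about $\gamma_-$. Here we use it at every point and every scale, with a short time interval as the small set.

The reason is that the supremum of $|f|$ over a cylinder depends on the future, so we cannot divide by it. It was observed in \cite{DG2} that for short times one can use the earlier values of the solution instead. We apply the vanishing estimate to the excess of $|f|^{p/2}$ over its earlier values. The error is then smaller than any power of the ratio of scales, \emph{uniformly in $p$}. This lets us choose $p$ last, and obtain a decay of the $p$-th moment of the oscillation that survives a union bound over all cylinders.

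Several other tools are borrowed. Comparison with the Kolmogorov kernel comes from \cite{PP}, and Moser's iteration with Lenglart's inequality from \cite{DG1}. The logarithmic transform and the wide cutoff function in Lemma \ref{l:growth} follow \cite{WZ,GI,DG2}. Absorbing lower order terms in extra variables is a classical device.

\subsection{Additional notation}

We write $\TT=\partial_t+v\cdot\nabla_x$. The symbols $\nabla,\dv,\Delta$ without a subscript act on the velocity. The bracket $\br\cdot\cdot$ is the $L^2$ product in $(x,v)$ at a fixed time. Suprema and oscillations are essential, and they are zero over null sets. For a cylinder $Q$, functions in $C_c^\infty(Q)$ are allowed to be nonzero at the final time. We fix $q=2+\frac1{2d}$.

\section{Galilean invariance and stochastic convolutions}

The change of variables $z\mapsto z^1\circ D_rz$, together with Brownian scaling, maps homogeneous equations to homogeneous equations. It keeps the values of $a$ and $\sigma$, and multiplies $b$ by $r$. Thus \eqref{e:parabolic} is preserved for $r\leq1$. The set $\{x\in\Omega\}$ becomes tilted, but the estimates of Section \ref{s:interior} do not involve it.

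We need Lenglart's inequality with a constant that tends to one as the exponent tends to zero. This form can be found in \cite{GS}.

\begin{lemma}\label{l:lenglart}
Let $X$ and $A$ be nonnegative, nondecreasing adapted processes on $[t_0,t_1]$. Suppose that $A$ is continuous, $A_{t_0}=0$, and $\E X_\tau\leq\E A_\tau$ for every stopping time $\tau$. Then $\E X_{t_1}^\vartheta\leq\vartheta^{-\vartheta}\,\E A_{t_1}^\vartheta$ for all $\vartheta\in(0,1]$.
\end{lemma}

\begin{proof}
Let $\vartheta<1$ and $s>0$. Stopping when $A$ reaches $\vartheta s$ gives
\[
\E\min(X_{t_1},s)\leq\E\min(A_{t_1},\vartheta s)+s\,\PP(A_{t_1}\geq\vartheta s).
\]
Multiply by $\vartheta(1-\vartheta)s^{\vartheta-2}$ and integrate in $s$. The left side becomes $\E X_{t_1}^\vartheta$, and the right side becomes $(\vartheta^{1-\vartheta}+(1-\vartheta)\vartheta^{-\vartheta})\E A_{t_1}^\vartheta$.
\end{proof}

The semigroup of the Kolmogorov operator $\TT-\Delta$ is
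\[
P_tH(x,v)=\int\Gamma_t(x-y-tw,v-w)H(y,w)\dd y\dd w,\quad \Gamma_t(x,v)=t^{-2d}\Gamma_1(t^{-\frac32}x,t^{-\frac12}v),
\]
where $\Gamma_1$ is a nondegenerate Gaussian density. On a time interval $(t_0,t_1]$, we define
\[
\Gamma[H](t)=\int_{t_0}^tP_{t-s}H(s)\dd s,\qquad \Gamma_W[H](t)=\int_{t_0}^tP_{t-s}H^k(s)\dd W^k_s.
\]

\begin{lemma}\label{l:kernel}
With norms over $(t_0,t_1]\times\R^{2d}$, and $C$ depending on $d$ and $t_1-t_0$,
\[
\|\Gamma[H_0+\dv H_1]\|_{L^q}\leq C(\|H_0\|_{L^2}+\|H_1\|_{L^2}),\qquad \E\|\Gamma_W[H]\|_{L^q}^2\leq C\,\E\|H\|_{L^2}^2.
\]
In the second inequality, $H$ is progressively measurable with values in $\ell^2$.
\end{lemma}

\begin{proof}
The operator $P_t$ is a measure preserving shear followed by convolution with $\Gamma_t$. For $P_t\dv$, the kernel is $(t\nabla_x+\nabla_v)\Gamma_t$. Since $2d(\frac12-\frac1q)=\frac1{2q}$, Young's inequality gives
\[
\|P_t\|_{L^2\to L^q}\leq Ct^{-\frac1{2q}},\qquad\|P_t\dv\|_{L^2\to L^q}\leq Ct^{-\frac12-\frac1{2q}}.
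\]
Both bounds are locally in $L^r$ for $\frac1r=\frac12+\frac1q$. The first claim follows from Young's inequality in time.

For the second, we apply the Burkholder-Davis-Gundy inequality at each $(t,x,v)$, integrate, and use Minkowski's inequality:
\[
\E\|\Gamma_W[H]\|_{L^q}^q\leq C\,\E\bigg(\int_{t_0}^{t_1}\Big(\int_s^{t_1}\|P_{t-s}H(s)\|_{L^q}^q\dd t\Big)^{2/q}\dd s\bigg)^{q/2}\leq C\,\E\|H\|_{L^2}^q.
\]
The same bound for $H\one_{t<\tau}$ controls $\Gamma_W[H]$ up to any stopping time $\tau$. We conclude by Lemma \ref{l:lenglart} with $\vartheta=2/q$.
\end{proof}

\section{The notion of solution}

Let $X$ be a process with integrable paths, and let $A$ be a continuous process. We write $\mathrm dX\leq\mathrm dA$ if, almost surely, the distributional time derivative of $X-A$ is nonpositive. Equality is understood in the same way. These relations pass to the limit when $X$ converges in $L^1$ and $A$ converges uniformly, both in probability.

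\begin{definition}\label{d:sol}
Let $Q$ be a cylinder and $\tau$ a stopping time. Let $f$ be progressively measurable, with $f,\nabla f\in L^2(Q\cap\{x\in\Omega\})$ almost surely. We call $f$ a weak solution up to $\tau$ if, for every $\varphi\in C_c^\infty(Q)$ whose support avoids $\gamma_0\cup\gamma_+$, we have for $t<\tau$
\begin{equation}\label{e:weak}
\begin{aligned}
\mathrm d\br f\varphi={}&\Big(\br f{\TT\varphi}-\br{a\nabla f+F}{\nabla\varphi}+\br{b\cdot\nabla f+G}\varphi\Big)\dd t\\
&+\Big(\int_{\partial\Omega\times\R^d}g\varphi\,(v\cdot n)_-\Big)\dd t+\br{\sigma^k\cdot\nabla f+h^k}\varphi\dd W^k.
\end{aligned}
\end{equation}
The brackets are integrals over $\Omega\times\R^d$. When $\tau$ is not mentioned, it is the final time of $Q$.
\end{definition}

This definition requires neither a trace nor continuity in time. For solutions up to $\tau$, condition \eqref{e:parabolic} is only needed for $t<\tau$.

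\subsection{Subsolutions}

It is convenient to build the chain rule into the definition of subsolution. Let $\A$ be the set of convex nondecreasing functions $\Psi\in C^2([0,\infty))$ such that $\Psi(0)=0$ and $\Psi''$ has compact support. Let $\A_0$ consist of those that vanish near zero. We extend the latter by zero to $\R$.

\begin{definition}\label{d:sub}
A progressively measurable $u\geq0$, with $u,\nabla u\in L^2(Q)$ almost surely, is a subsolution in $Q$ if for all $\Psi\in\A$ and all nonnegative $\varphi\in C_c^\infty(Q)$,
\begin{equation}\label{e:sub}
\begin{aligned}
\mathrm d\br{\Psi(u)}\varphi\leq{}&\Big(\br{\Psi(u)}{\TT\varphi}-\br{a\nabla\Psi(u)}{\nabla\varphi}+\br{b\cdot\nabla\Psi(u)}\varphi\Big)\dd t\\
&-\lambda\br{\Psi''(u)|\nabla u|^2}\varphi\dd t+\br{\sigma^k\cdot\nabla\Psi(u)}\varphi\dd W^k.
\end{aligned}
\end{equation}
\end{definition}

The coefficients only matter where $\nabla u\neq0$, and we extend them elsewhere in any way that respects \eqref{e:parabolic}. By approximation, $\varphi$ may be Lipschitz. The process $\br{\Psi(u)}\varphi$ is nonnegative and starts at zero. Hence \emph{the integral of the right side of \eqref{e:sub} over the whole time interval is almost surely nonnegative}. This is how we use \eqref{e:sub} in the estimates.

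\begin{lemma}\label{l:closure}
\begin{enumerate}
\item If \eqref{e:sub} holds for $t<\tau$, where $\tau$ is a stopping time, then it holds at all times for $u\one_{t<\tau}$.
\item Let $u_i$ be subsolutions, and let the events $\mathcal B_i$ form a countable partition. If $\sum_i\one_{\mathcal B_i}u_i$ is progressively measurable, then it is a subsolution.
\item Let $u$ be as in Definition \ref{d:sub}, but possibly changing sign, and suppose that \eqref{e:sub} holds for all $\Psi\in\A_0$. Let $\Phi$ be convex, nondecreasing and Lipschitz, with $\Phi(0)=0$. Then $\Phi(u_+)$ is a subsolution.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), write \eqref{e:sub} as $\mathrm dX\leq\mathrm dA$. After stopping, $X-A$ is unchanged before $\tau$ and equals $-A_\tau$ afterwards. Since $X\geq0$, the jump is downwards.

Part (2) holds because two It\^o integrals agree almost surely on any event where their integrands agree.

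For (3), truncate and mollify $\Phi'$ to get $\Phi_j\in\A_0$ such that $\Phi_j'$ converges boundedly to the left derivative of $\Phi$ on $(0,\infty)$. If $\Psi\in\A$, then $\Psi\circ\Phi_j\in\A_0$ and $(\Psi\circ\Phi_j)''\geq\Psi''(\Phi_j)(\Phi_j')^2$. Thus \eqref{e:sub} holds for $\Phi_j(u)$. Almost surely, $\Phi_j(u)$ and its velocity gradient converge in $L^2$ to those of $\Phi(u_+)$. Since $\Psi'$ and $\Psi''$ are bounded and continuous, every term passes to the limit.
\end{proof}

If $\Phi$ is as in (3) but not Lipschitz, then $\Phi(u_+)$ is an increasing limit of subsolutions. This applies to the powers $u^s$, $s\geq1$, of a subsolution.

\subsection{Extension by zero}

The following lemma is the stochastic form of the extension principle in \cite{S}.

\begin{lemma}\label{l:zero}
Let $f$ solve a homogeneous equation in $Q$ up to $\tau$. Let $c\in\R$, and assume that $g\leq c$ on $\gamma_-\cap Q\cap\{t<\tau\}$ almost surely. Then $(f-c)_+\one_{x\in\Omega}\one_{t<\tau}$ is a subsolution in all of $Q$.
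\end{lemma}

\begin{proof}
Set $u=(f-c)\one_{x\in\Omega}$. It satisfies \eqref{e:weak} with boundary value $g-c\leq0$, and $\nabla u=\one_{x\in\Omega}\nabla f$. By Lemma \ref{l:closure}, it is enough to prove \eqref{e:sub} for $\Psi\in\A_0$ and $t<\tau$.

Suppose first that $\supp\varphi$ avoids $\gamma_0\cup\gamma_+$. Using a partition of unity, we may assume that it lies in a small box whose closure also avoids this set. Let the subscript $\eps$ denote ordinary convolution in $(x,v)$ with $\eps^{-2d}\eta(\cdot/\eps)$, where $\eta\geq0$ is a mollifier. We test \eqref{e:weak} with translates of this kernel. For each $(x,v)$ in the box, $u_\eps$ agrees for almost every $t$ with a continuous semimartingale, and
\[
\mathrm du_\eps=\big({-v}\cdot\nabla_xu_\eps+e_\eps+\dv(a\nabla u)_\eps+(b\cdot\nabla u)_\eps+j_\eps\big)\dd t+(\sigma^k\cdot\nabla u)_\eps\dd W^k.
\]
Here $j_\eps\leq0$ is the mollified boundary term. The commutator $e_\eps$ is the convolution of $u$ with $\eps^{-2d}(v\cdot\nabla_x\eta)(\cdot/\eps)$. This kernel has integral zero, so $e_\eps\to0$ in $L^2$.

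Apply It\^o's formula to $\Psi(u_\eps)\varphi$, integrate in $(x,v)$ by the stochastic Fubini theorem, and discard $\Psi'(u_\eps)j_\eps\varphi\leq0$. After integration by parts, the terms containing $\Psi''$ add up to
\[
-\Big\langle\Psi''(u_\eps)\Big((a\nabla u)_\eps\cdot\nabla u_\eps-\tfrac12|(\sigma\cdot\nabla u)_\eps|^2\Big),\varphi\Big\rangle\dd t.
\]
Almost surely, every mollified function converges in $L^2$, while $\Psi'(u_\eps)$ and $\Psi''(u_\eps)$ converge boundedly in measure. We let $\eps\to0$ and use \eqref{e:parabolic} to obtain \eqref{e:sub}.

Now let $\varphi\geq0$ be arbitrary. Write $\Omega=\{\psi<0\}$, where $\psi$ is locally $C^{1,1}$ and $\nabla_x\psi\neq0$ on $\partial\Omega$. Take a smooth nondecreasing $\chi$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$, and define
\[
\zeta_\delta=1-\chi(\psi/\delta)\,\chi(v\cdot\nabla_x\psi/\delta).
\]
This Lipschitz function vanishes near $\gamma_0\cup\gamma_+$, so \eqref{e:sub} holds for $\varphi\zeta_\delta$. Also, $\zeta_\delta\to1$ on $\{x\in\Omega\}$ as $\delta\to0$. Let
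\[
V_\delta=\supp\varphi\cap\{|\psi|\leq2\delta,\ |v\cdot\nabla_x\psi|\leq2\delta\}.
\]
Its measure is at most $C\delta^2$. The part of $\TT\zeta_\delta$ in which the derivative falls on $\chi(\psi/\delta)$ is nonpositive when $v\cdot\nabla_x\psi\geq0$. Therefore, on $\supp\varphi\cap\{x\in\Omega\}$,
\[
(\TT\zeta_\delta)_++|\nabla\zeta_\delta|\leq C\delta^{-1}\one_{V_\delta}.
\]
The terms of \eqref{e:sub} that contain derivatives of $\zeta_\delta$ are thus bounded above by a function of time whose $L^1$ norm is at most $C(\|u\|_{L^2(V_\delta)}+\|\nabla u\|_{L^2(V_\delta)})$. This tends to zero almost surely. The other terms converge by dominated convergence.
\end{proof}

\subsection{Removing the lower order terms}\label{s:lift}

We reduce the main theorems to homogeneous equations. Fix $N$ and $\beta$. Let $Y_\beta(t)$ be defined like $Y_\beta$, with all norms restricted to times before $t$. This process is adapted, nondecreasing and left-continuous. The stopping time
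\[
\tau=\inf\{t:Y_\beta(t)>N\}\wedge t^0
\]
satisfies $Y_\beta(\tau)\leq N$, and $\tau=t^0$ on $\{Y_\beta\leq N\}$.

We add two positions $x'\in\R^2$ and two velocities $y\in\R^2$. The new domain $\Omega\times\R^2$ satisfies \eqref{e:kappa} with the same $\kappa$. The new center $\tilde z^0$ is $z^0$ with $x'=y=0$.

\begin{lemma}\label{l:lift}
The function $\tilde f=e^{y_1}f+Ny_2$ solves a homogeneous equation in $\HH_1(\tilde z^0)$ up to $\tau$, with boundary value $\tilde g=e^{y_1}g+Ny_2$. Its parameters depend only on those of \eqref{e:main}. If $S=0$, the terms $Ny_2$ may be omitted.
\end{lemma}

\begin{proof}
Let $\omega=e^{y_1}\nabla_y\tilde f/|\nabla_y\tilde f|^2$. Then $\omega\cdot\nabla_y\tilde f=e^{y_1}$ and $|\omega|\leq C/(|f|+N)$. By \eqref{e:lower}, $(|F|+|G|+|h|)|\omega|\leq C$ for $t<\tau$. For $(\xi,\eta)\in\R^d\times\R^2$ and a constant $K$, define
\[
\tilde a(\xi,\eta)=\big(a\xi+(\omega\cdot\eta)F,\ K\eta\big),\qquad\tilde b=(b,\ G\omega-Ke_1),\qquad\tilde\sigma^k=(\sigma^k,\ h^k\omega).
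\]
The quadratic form in \eqref{e:parabolic} is at least $\lambda|\xi|^2-C|\xi||\eta|+(K-C)|\eta|^2$. For large $K$, this is at least $\frac\lambda2(|\xi|^2+|\eta|^2)$.

We have $y\cdot\nabla_{x'}\tilde f=0$ and $\Delta_y\tilde f=\partial_{y_1}\tilde f$, so the two terms containing $K$ cancel. The remaining terms are those of \eqref{e:main} multiplied by $e^{y_1}$. In weak form, the identity for a test function $\tilde\varphi$ is \eqref{e:weak} for $\int e^{y_1}\tilde\varphi\dd x'\dd y$, plus the divergence theorem for $Ny_2$. If $S=0$ and $\tilde f=e^{y_1}f$, we use the same $\omega$ where $f\neq0$, and $\omega=0$ where $f=0$. At the latter points, $F$, $G$ and $h$ vanish.
\end{proof}

We call a solution of a homogeneous equation in $\HH_1(z^0)$ up to $\tau$ \emph{normalized} if almost surely
\begin{equation}\label{e:normal}
\|f\|_{L^2(\HH_1(z^0)\cap\{t<\tau\})}\leq1,\qquad\|g\|_{C^\beta(Q_1(z^0)\cap\{t<\tau\})}\leq1.
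\end{equation}
For a suitable dimensional constant $C$, the function $\tilde f/(CN)$ is normalized.

\section{Estimates without boundary}\label{s:interior}

Constants in this section depend only on the parameters, unless we say otherwise. We start with the energy estimate.

\begin{lemma}\label{l:energy}
Let $u$ be a subsolution in $Q$, and let $\varphi\in C_c^\infty(Q)$ with $0\leq\varphi\leq1$. Then
\[
\E\int|\nabla u|^2\varphi^2\leq C\big(1+\|\TT\varphi\|_{L^\infty}+\|\nabla\varphi\|_{L^\infty}^2\big)\,\E\int_{\supp\varphi}u^2.
\]
\end{lemma}

\begin{proof}
Assume that the right side is finite. By Lemma \ref{l:closure}(1) and monotone convergence, we may stop $u$ so that $\|\nabla u\|_{L^2}$ is a bounded random variable. The stochastic integral in \eqref{e:sub} then has mean zero. Use the test function $\varphi^2$ and functions $\Psi_j\in\A$ with $\Psi_j'(0)=0$ and $\Psi_j''\uparrow2$. Taking expectations and letting $j\to\infty$, we get
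\[
2\lambda\,\E\int|\nabla u|^2\varphi^2\leq C\,\E\int\Big(u^2|\TT\varphi|+u|\nabla u|\,\varphi(|\nabla\varphi|+\varphi)\Big).
\]
Young's inequality finishes the proof.
\end{proof}

The hypoelliptic structure enters through the next lemma. It gives both the gain of integrability and the propagation of information in $x$.

\begin{lemma}\label{l:compare}
Let $u$ be a subsolution in $Q_R$ and $0\leq\varphi\in C_c^\infty(Q_R)$. Assume that $\E\int_{\supp\varphi}|\nabla u|^2<\infty$. Then, almost surely and almost everywhere,
\[
\varphi u\leq\Gamma[u(\TT-\Delta)\varphi]+Z,
\]
where
\[
\E\|Z\|_{L^q}^2\leq C_R\big(\|\varphi\|_{L^\infty}+\|\nabla\varphi\|_{L^\infty}\big)^2\,\E\int_{\supp\varphi}|\nabla u|^2.
\]
\end{lemma}

\begin{proof}
Let $\xi\geq0$ be smooth and compactly supported in $\{-R^2<t<0\}$. Put $\zeta(s)=\int_s^0P_{t-s}^*\xi(t)\dd t$. This function is smooth and nonnegative, and $(-\TT-\Delta)\zeta=\xi$. We use \eqref{e:sub} with $\Psi(s)=s$ and the test function $\varphi\zeta$. Substituting $\TT\zeta=-\xi-\Delta\zeta$ and integrating by parts in $v$, we find
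\[
\int\varphi u\xi\leq\int\Big(\zeta u(\TT-\Delta)\varphi+\zeta H_0-\nabla\zeta\cdot H_1\Big)+\int\br{H^k}\zeta\dd W^k,
\]
where
\[
H_0=\varphi b\cdot\nabla u-(a+I)\nabla u\cdot\nabla\varphi,\qquad H_1=\varphi(a-I)\nabla u,\qquad H^k=\varphi\sigma^k\cdot\nabla u.
\]
Let $Z=\Gamma[H_0+\dv H_1]+\Gamma_W[H]$. By the ordinary and stochastic Fubini theorems, the right side equals $\int\xi\,(\Gamma[u(\TT-\Delta)\varphi]+Z)$. A countable dense family of functions $\xi$ gives the pointwise inequality. Lemma \ref{l:kernel} gives the bound for $Z$.
\end{proof}

\begin{proposition}\label{p:sup}
Let $u$ be a subsolution in $Q_1$, or an increasing limit of subsolutions. For $\frac12\leq\rho<\rho'\leq1$,
\begin{align}
\E\|u\|_{L^q(Q_\rho)}^2&\leq C(\rho'-\rho)^{-4}\,\E\|u\|^2_{L^2(Q_{\rho'})},\label{e:gain}\\
\E\sup_{Q_\rho}u^2&\leq C(\rho'-\rho)^{-C}\,\E\|u\|^2_{L^2(Q_{\rho'})}.\label{e:sup}
\end{align}
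\end{proposition}

\begin{proof}
By monotone convergence, we may assume that $u$ is a subsolution, and we may assume that the right sides are finite. Apply Lemma \ref{l:compare} with a cutoff equal to one on $Q_\rho$ and supported in $Q_{(\rho+\rho')/2}$. Together with Lemmas \ref{l:kernel} and \ref{l:energy}, it gives \eqref{e:gain}.

Set $s_j=(q/2)^j$, $\rho_j=\rho+2^{-j}(\rho'-\rho)$ and $I_j=\E\|u\|^2_{L^{2s_j}(Q_{\rho_j})}$. Suppose that $I_j<\infty$. Inequality \eqref{e:gain} applies to $(u\one_{t<\tau})^{s_j}$ for every stopping time $\tau$. This is the hypothesis of Lemma \ref{l:lenglart} for
\[
X_t=\|u\|^{2s_j}_{L^{2s_{j+1}}(Q_{\rho_{j+1}}\cap\{s<t\})},\qquad A_t=\frac{C16^j}{(\rho'-\rho)^4}\,\|u\|^{2s_j}_{L^{2s_j}(Q_{\rho_j}\cap\{s<t\})}.
\]
With $\vartheta=1/s_j$, we obtain $I_{j+1}\leq\big(Cs_j16^j(\rho'-\rho)^{-4}\big)^{1/s_j}I_j$. The product of these factors converges, because $\sum(1+j)/s_j<\infty$. Fatou's lemma yields \eqref{e:sup}.
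\end{proof}

The following consequence is our version of the vanishing argument in \cite{S}. We will apply it to high powers of a solution, and it matters that the constant does not see the power.

\begin{corollary}\label{c:thin}
Let $u$ be as in Proposition \ref{p:sup}, and assume that it vanishes outside a deterministic set $V\subset Q_1$. For every $l\in\mathbb N$,
\[
\E\sup_{Q_{1/2}}u^2\leq C_l|V|^l\,\E\sup_{Q_1}u^2.
\]
\end{corollary}

\begin{proof}
We have $\|u\|^2_{L^2(Q_{\rho'})}\leq|V|\sup_{Q_{\rho'}}u^2$. Apply \eqref{e:sup} $l$ times, with equally spaced radii between $1/2$ and $1$.
\end{proof}

We end this section with a growth lemma. Define
\[
Q^-=(-3,-2]\times B_6\times B_1,\qquad\mu=|Q^-\cap\{x_1>5\}|<|Q^-|/2.
\]
The lemma fails with some probability. We can make that probability as small as we like without changing the geometry.

\begin{lemma}\label{l:growth}
There is $R\geq30$, depending only on $d$, such that for every $\delta>0$ there is $\theta\in(0,1)$ with the following property. If $u$ is a subsolution in $Q_R$ and $u\leq1$, then
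\[
\PP\Big(|\{u=0\}\cap Q^-|\geq\mu\ \text{ and }\ \sup_{Q_1}u>1-\theta\Big)\leq\delta.
\]
\end{lemma}

\begin{proof}
We first choose the cutoff. Let $\chi(t)$ be smooth and nondecreasing, equal to $0$ for $t\leq-4$ and to $1$ for $t\geq-7/4$, with $\chi'\geq1/4$ on $[-3,-2]$. Let $\zeta\in C_c^\infty(B_2\times B_2)$ take values in $[0,1]$ and equal one on $B_1\times B_1$. For $\ell\geq10$, set $R=3\ell$ and
\[
\varphi(t,x,v)=\chi(t)\,\zeta\Big(\frac{x-tv}\ell,\frac v\ell\Big).
\]
Then $\varphi\in C_c^\infty(Q_R)$ and $\varphi=1$ on $Q_{5/4}$. The second factor is annihilated by $\TT$ and equals one on $Q^-$. Hence
\begin{equation}\label{e:cutoff}
(\TT-\Delta)\varphi\geq\tfrac14\one_{Q^-}-C_d\,\ell^{-2}\one_{t>-4}.
\end{equation}
Between points of $Q^-$ and points of $Q_{5/4}$, the Kolmogorov kernel is bounded below by some $c_d>0$. We fix $\ell$ and $c\in(0,1/4)$, depending only on $d$, so that $c_d\mu/4-4C_d\ell^{-2}\geq2c$.

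Let $L\geq1$. Choose $\Psi\in\A$ with $\Psi(s)=-\log(1-(1-e^{-L})s)$ on $[0,1]$. On this interval, $\Psi''=(\Psi')^2$ and $0\leq\Psi\leq L$. Take a cutoff $\varphi_1\in C_c^\infty(Q_R)$ equal to one on $\supp\varphi$, and use $\varphi_1^2$ in \eqref{e:sub}. Stopping as in Lemma \ref{l:energy}, we get
\[
\lambda\,\E\int|\nabla\Psi(u)|^2\varphi_1^2\leq CL+C\,\E\int|\nabla\Psi(u)|\varphi_1.
\]
Thus the subsolution $w=\Psi(u)/L$ satisfies $0\leq w\leq1$ and $\E\int_{\supp\varphi}|\nabla w|^2\leq C/L$.

Since $\Gamma[(\TT-\Delta)\varphi]=\varphi$, Lemma \ref{l:compare} tells us that in $Q_{5/4}$
\[
w\leq1-\Gamma[(1-w)(\TT-\Delta)\varphi]+Z,\qquad\E\|Z\|^2_{L^2(Q_{5/4})}\leq C/L.
\]
Let $\mathcal D=\{|\{u=0\}\cap Q^-|\geq\mu\}$. On this event, \eqref{e:cutoff} and the choice of $c$ give $w\leq1-2c+Z$ in $Q_{5/4}$. Since $\mathcal D\in\FF_{-2}$, the function $\one_{\mathcal D}(w-1+2c)_+$ is a subsolution in $Q_{5/4}$ by Lemma \ref{l:closure}. It is bounded by $|Z|$. A rescaling of \eqref{e:sup} and Chebyshev's inequality give
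\[
\PP\Big(\mathcal D\cap\Big\{\sup_{Q_1}w>1-c\Big\}\Big)\leq\frac C{c^2L}.
\]
Choose $L$ so that this is at most $\delta$, and define $\theta$ by $\Psi(1-\theta)=(1-c)L$.
\end{proof}

\section{The upper bound}

Once the solution is extended by zero, the boundary plays no further role in Theorem \ref{t:bound}. What remains is to obtain moments of every order from an $L^2$ bound.

\begin{lemma}\label{l:bound}
If $f$ is a normalized solution, then for every $p>0$,
\[
\E\sup_{\HH_{3/4}(z^0)\cap\{t<\tau\}}|f|^p\leq C_p.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{l:zero}, $u=(\pm f-1)_+\one_{x\in\Omega}\one_{t<\tau}$ is a subsolution in $Q_1(z^0)$, and $\|u\|_{L^2}\leq1$. We translate $z^0$ to the origin. Let $\iota=2-4/q>0$. For $s\geq2$, H\"older's inequality and \eqref{e:gain} give
\[
\E\int_{Q_\rho}u^{s+\iota}\leq\E\Big[\|u^{s/2}\|^2_{L^q(Q_\rho)}\|u\|_{L^2}^\iota\Big]\leq C(\rho'-\rho)^{-4}\,\E\int_{Q_{\rho'}}u^s.
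\]
Starting from $s=2$, finitely many steps give $\E\int_{Q_{7/8}}u^s\leq C$ for some $s\geq\max(p,2)$. Now apply \eqref{e:sup} to $u^{s/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bound}]
Apply Lemma \ref{l:bound} to the function $\tilde f/(CN)$ of Section \ref{s:lift}, with $\beta=0$. The set $\HH_{3/4}(\tilde z^0)$ contains the product of $\HH_{1/2}(z^0)$ with $\{|x'|,|y|<1/10\}$. There we have $f=e^{-y_1}(\tilde f-Ny_2)$. Finally, $\tau=t^0$ on $\{Y_0\leq N\}$.
\end{proof}

\section{H\"older continuity}

As in \cite{S}, we distinguish the scales at which a cylinder meets $\gamma_-$ from those at which it does not. In the first case, part of the past lies outside the domain. The next lemma includes the curvature in that observation, so that we do not need to flatten the boundary.

\begin{lemma}\label{l:geometry}
Assume that $r\leq1$, that $49\kappa(1+|v^1|)^2r\leq1$, and that $Q_r(z^1)$ meets $\gamma_-$. Then the points $z\in Q^-$ for which $z^1\circ D_rz$ lies outside $\{x\in\Omega\}$ form a set of measure at least $\mu$.
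\end{lemma}

\begin{proof}
Let $z^1\circ D_r\bar z\in\gamma_-$ with $\bar z\in Q_1$, and let $n$ be the normal at this point. Then $v^1\cdot n<r$. Take $z\in Q^-$ with $x\cdot n>5$. The positions of $z^1\circ D_rz$ and $z^1\circ D_r\bar z$ differ by
\[
e=r^3(x-\bar x)+r^2(t-\bar t)v^1,\qquad\text{where }-3<t-\bar t<0.
\]
Hence $e\cdot n>4r^3-3r^3=r^3$, while $\kappa|e|^2\leq49\kappa(1+|v^1|)^2r^4\leq r^3$. By \eqref{e:kappa}, the first of these positions is not in $\Omega$.
\end{proof}

We come to the central step. For a fixed center $z^1$, stopping time $\tau$ and exponent $p$, write
\[
\nn X_r=\Big(\E\sup_{\HH_r(z^1)\cap\{t<\tau\}}|X|^p\Big)^{1/p}.
\]
An \emph{$r$-level} is an $\FF_{t^1-r^2}$-measurable random variable with countably many values. It is known before the cylinder $Q_r(z^1)$ starts, so it can be subtracted from a solution there.

\begin{lemma}\label{l:step}
For every $m\in\mathbb N$ there are $\eps\in(0,1/2)$ and $p_1\geq2$, depending only on $m$ and the parameters, such that the following holds for $p\geq p_1$. Let $r\leq1$ and $49\kappa(1+|v^1|)^2r\leq1$. Let $f$ solve a homogeneous equation in $\HH_r(z^1)$ up to $\tau$, and let $c$ be an $r$-level with $\nn{f-c}_r<\infty$.
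\begin{enumerate}
\item[(a)] If $Q_r(z^1)$ does not meet $\gamma_-$, there is an $\eps r$-level $c'$ such that
\[
\nn{f-c'}_{\eps r}\leq\eps^{m/p}\nn{f-c}_r.
\]
\item[(b)] If $Q_{\eps r}(z^1)$ meets $\gamma_-$, and $|g-c|\leq\nu$ on $\gamma_-\cap Q_r(z^1)\cap\{t<\tau\}$ for a constant $\nu$, then
\[
\nn{f-c}_{\eps r}\leq\eps^{m/p}\nn{f-c}_r+\nu.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use coordinates in which $Q_r(z^1)$ is $Q_1$. In case (a), put $\nu=0$. Define
\[
u_\pm=(\pm(f-c)-\nu)_+\one_{x\in\Omega}\one_{t<\tau},\qquad u=\max(u_+,u_-),\qquad I=\nn{f-c}_r^p.
\]
The functions $u_\pm$ are subsolutions in $Q_1$. To see this, fix a value of $c$, apply Lemma \ref{l:zero} with the stopping time that equals $\tau$ when $c$ takes this value and $-1$ otherwise, and use Lemma \ref{l:closure}(2). We have $\E\sup_{Q_1}u^p\leq I$. Let $\rho=R\eps\leq1/2$, with $R$ from Lemma \ref{l:growth}. The numbers $\eps$, $\delta$ and $p_1$ are chosen at the end.

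\smallskip
\emph{Step 1: a bound that is known in advance.}
Let $M_0$ be the supremum of $u$ over $Q_1\cap\{t<-\rho^2\}$. Let $M$ be the smallest element of $\{0\}\cup\{2^{i/p}:i\in\mathbb Z\}$ that is at least $4^{1/p}M_0$. Then $M$ is $\FF_{-\rho^2}$-measurable and $\E M^p\leq8I$. Consider
\[
w_\pm=\big(u_\pm^{p/2}-\tfrac12M^{p/2}\big)_+.
\]
These functions vanish for $t<-\rho^2$. In particular they are progressively measurable, although $M$ is not known at earlier times. The same is true of their Lipschitz approximations from below. By Lemma \ref{l:closure}(2) and (3), $w_\pm$ are increasing limits of subsolutions in $Q_1$. They live in a set of measure $C\rho^2$, and $w_\pm^2\leq u^p$.

Let $U=\sup_{Q_\rho}u$. When $U>M$, we have $U^p\leq4\max_\pm\sup_{Q_{1/2}}w_\pm^2$. Corollary \ref{c:thin} with $l=m+1$ gives
\begin{equation}\label{e:overshoot}
\E[U^p\,;\,U>M]\leq C_m\eps^{2m+2}I.
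\end{equation}
The constant $C_m$ does not depend on $p$.

\smallskip
\emph{Step 2: the growth lemma.}
Let $\mathcal D_\pm$ be the event that $u_\pm\circ D_\eps$ vanishes on a subset of $Q^-$ of measure at least $\mu$. Both events belong to $\FF_{-2\eps^2}$. With $\theta=\theta(\delta)$ from Lemma \ref{l:growth}, define
\[
\mathcal B=\{U\leq M\}\cap\bigcup_\pm\Big(\mathcal D_\pm\cap\Big\{\sup_{Q_\eps}u_\pm>(1-\theta)M\Big\}\Big).
\]
Note that $\mathcal B$ does not meet $\{M=0\}$. Condition on a positive value of $M$ that has positive probability. The increments of $W$ after time $-\rho^2$ are still Brownian. Let $\tau'$ be the first time at which the running supremum of $u$ in $Q_\rho$ exceeds $M$, or $\tau'=0$ if there is no such time. Then $u_\pm\one_{t<\tau'}/M$ are subsolutions in $Q_\rho$ bounded by one, and they agree with $u_\pm/M$ on $\{U\leq M\}$. Lemma \ref{l:growth}, rescaled by $\eps$, shows that $\mathcal B$ has conditional probability at most $2\delta$. Summing over the values of $M$,
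\begin{equation}\label{e:bad}
\E[M^p\,;\,\mathcal B]\leq16\delta I.
\end{equation}

\smallskip
\emph{Step 3: the new level.}
Define $K$ by $e^{-K}=\eps^m/16$. Assume that $p\geq2K/\theta$, and put $\theta'=K/p\leq\theta/2$.

In case (a), one of $u_+,u_-$ vanishes at each point, so at least one of the events $\mathcal D_\pm$ occurs. Set $c'=c-\theta'M$ on $\mathcal D_+$, and $c'=c+\theta'M$ otherwise. This is an $\eps r$-level. Let $X$ be the supremum of $|f-c'|$ over the part of $Q_\eps$ where $x\in\Omega$ and $t<\tau$. On $\{U\leq M\}\setminus\mathcal B$, when $\mathcal D_+$ occurs, we have $-M\leq f-c\leq(1-\theta)M$ in that set. The situation is symmetric when it does not occur. Therefore
\begin{equation}\label{e:cases}
X\leq(1-\theta')M\ \text{ on }\{U\leq M\}\setminus\mathcal B,\qquad X\leq(1+\theta')\max(U,M)\ \text{ always}.
\end{equation}
In case (b), both events $\mathcal D_\pm$ occur, by Lemma \ref{l:geometry} at radius $\eps r$. Then \eqref{e:cases} holds for $X=\sup_{Q_\eps}u$.

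The shift is only of order $1/p$, so that $(1\pm\theta')^p\leq e^{\pm K}$. Combining \eqref{e:overshoot}, \eqref{e:bad} and \eqref{e:cases}, we get in both cases
\[
\E X^p\leq\Big(8e^{-K}+e^K\big(16\delta+C_m\eps^{2m+2}\big)\Big)I=\Big(\tfrac12+256\,\delta\eps^{-2m}+16C_m\eps^2\Big)\eps^mI.
\]
First choose $\eps\leq1/(2R)$ with $16C_m\eps^2\leq1/4$. Then take $\delta=\eps^{2m}/1024$, which determines $\theta$. Finally, let $p_1=\max(2,2K/\theta)$. We obtain $\E X^p\leq\eps^mI$. This proves (a), and it proves (b) because $|f-c|\leq u+\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:holder}]
We first treat a normalized solution. Take $m=6d+5$ in Lemma \ref{l:step}, and let $p\geq p_0:=\max(p_1,2m/\beta)$. Let $r_0$ be the largest number in $(0,1/10]$ with $49\kappa(2+|v^0|)^2r_0\leq1$. Fix $z^1\in Q_{3/5}(z^0)$, not necessarily in the domain. Then $Q_{r_0}(z^1)\subset Q_{3/4}(z^0)$. We claim that
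\begin{equation}\label{e:decay}
\E\Big(\osc_{\HH_r(z^1)\cap\{t<\tau\}}f\Big)^p\leq Cr^m\qquad\text{for all }r\leq r_0.
\end{equation}

Set $r_j=\eps^jr_0$. Let $J\leq\infty$ be the first index for which $Q_{r_j}(z^1)$ does not meet $\gamma_-$. We construct $r_j$-levels $c_j$ and estimate $a_j=\nn{f-c_j}_{r_j}$.

For $j=0$ and for $j<J$, let $c_j$ be the value of $g$ at $z^1\circ(-r_j^2,0,0)$, rounded down to a multiple of $r_j^\beta$. If $\tau\leq t^1-r_j^2$, we set $c_j=0$ instead. By \eqref{e:normal},
\[
|g-c_j|\leq5r_j^\beta\qquad\text{in }Q_{r_j}(z^1)\cap\{t<\tau\}.
\]
Lemma \ref{l:bound} gives $a_0\leq C$. If $j+1<J$, Lemma \ref{l:step}(b) applies. Moreover, $|c_{j+1}-c_j|\leq10r_j^\beta$ whenever $Q_{r_{j+1}}(z^1)\cap\{t<\tau\}$ is nonempty. Hence
\[
a_{j+1}\leq\eps^{m/p}a_j+15r_j^\beta.
\]
Since $m/p\leq\beta/2$, it follows that $a_j\leq C\eps^{jm/p}$ for $j<J$. If $0<J<\infty$, we take $c_J=c_{J-1}$, so that $a_J\leq a_{J-1}$. For $j\geq J$, Lemma \ref{l:step}(a) provides $c_{j+1}$ with $a_{j+1}\leq\eps^{m/p}a_j$. Thus $a_j\leq C\eps^{jm/p}$ for all $j$, which proves \eqref{e:decay}.

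We now pass from one center to all of them, working in the frame of $z^0$. Let $c_*>0$ be a small dimensional constant. For each dyadic $r\leq r_0$, let $\mathcal G_r$ be the set of points of the lattice $c_*r^3\mathbb Z^{1+2d}$ that lie in $Q_{3/5}$. It has at most $Cr^{-6d-3}$ elements. For $z\in Q_{1/2}$, the Euclidean ball of radius $c_*r^3$ around $z$, intersected with $\{t\leq0\}$, lies in $Q_r(z^1)$ for some $z^1\in\mathcal G_r$. Indeed, take a nearest lattice point among those whose time is at least $\min(t+c_*r^3,0)$ and at most $0$. Define
\[
\Xi^p=\sum_{r\text{ dyadic},\ r\leq r_0}\ \sum_{z^1\in\mathcal G_r}r^{-1}\Big(\osc_{\HH_r(z^1)\cap\{t<\tau\}}f\Big)^p.
\]
By \eqref{e:decay} and the choice of $m$, we have $\E\Xi^p\leq C\sum_rr\leq C$. Any two Lebesgue points $z,z'$ of $f$ in $\HH_{1/2}\cap\{t<\tau\}$ with $|z-z'|\leq c_*r_0^3/10$ satisfy
\[
|f(z)-f(z')|\leq C\,\Xi\,|z-z'|^{1/(3p)}.
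\]
Lemma \ref{l:bound} takes care of distant points. We conclude that $f$ has a H\"older continuous version on $\HH_{1/2}\cap\{t<\tau\}$, whose $C^{1/(3p)}$ norm has $p$-th moment at most $C$.

If $z^1\in\gamma_-\cap Q_{1/2}(z^0)$, then $J=\infty$. On $\{\tau=t^0\}$ we have $c_j\to g(z^1)$, and $a_j\to0$ shows that $f(z^1)=g(z^1)$ almost surely on this event. A countable dense set of such points gives the boundary condition everywhere.

For a general solution, apply the above to $\tilde f/(CN)$ from Section \ref{s:lift}. On $\{Y_\beta\leq N\}$, the continuous version of $e^{-y_1}(\tilde f-Ny_2)$ is independent of $(x',y)$ near $x'=y=0$, and its restriction to $x'=y=0$ is a version of $f$. This gives the estimate and the boundary condition. These events exhaust the probability space as $N\to\infty$.
\end{proof}

To prove \eqref{e:moments}, let $X=\|f\|_{C^\alpha(\HH_{1/2}(z^0))}$ and $N=(\E Y_\beta^{2p})^{1/(2p)}$. We may assume that $0<N<\infty$. Theorem \ref{t:holder} with exponent $4p$, together with the inequalities of H\"older and Chebyshev, gives
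\[
\E X^p\leq CN^p+\sum_{j\geq1}\E[X^{4p};Y_\beta\leq2^jN]^{\frac14}\,\PP(Y_\beta>2^{j-1}N)^{\frac34}\leq CN^p\sum_{j\geq0}2^{-jp/2}.
\]

\subsection{Specular reflection}\label{s:specular}

Since the coefficients may be discontinuous, the mirror extension of \cite{GHJO} is available. We say that $f$ satisfies the specular reflection condition if \eqref{e:weak} holds without the boundary integral, for all compactly supported $C^1$ test functions such that $\varphi(t,x,v)=\varphi(t,x,v-2(v\cdot n)n)$ for $x\in\partial\Omega$.

\begin{corollary}
Let $\partial\Omega$ be of class $C^3$. Let $f$ solve \eqref{e:main} in $(0,T]\times\Omega\times\R^d$ with specular reflection, with $f$ and $\nabla f$ almost surely square integrable on bounded sets. On each compact subset of $(0,T]\times\overline\Omega\times\R^d$, the solution is almost surely H\"older continuous, with a deterministic exponent.
\end{corollary}

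\begin{proof}
Near a boundary point, use normal coordinates $x=\phi(y)$ and $v=D\phi(y)w$. The map $\phi$ is $C^2$, the domain becomes $\{y_1<0\}$, and the reflection becomes the map $\mathcal R$ that changes the sign of the first coordinate. We have $v\cdot\nabla_x=w\cdot\nabla_y+B(y,w)\cdot\nabla_w$ with $B$ locally bounded. The Jacobian is $\mathcal J(y)=(\det D\phi)^2$. Testing with $\varphi/\mathcal J$, we obtain an equation of the form \eqref{e:main} in $(y,w)$. Apart from the linear change of the velocity, $F$ gains the term $-Bf$ and $G$ gains the term $-f\,w\cdot\nabla_y\log\mathcal J$. Thus \eqref{e:parabolic} and \eqref{e:lower} hold locally.

For $y_1>0$, extend $f,G,h,S$ by their values at $(t,\mathcal Ry,\mathcal Rw)$. Extend $a,b,\sigma^k,F$ by the values of $\mathcal Ra\mathcal R,\mathcal Rb,\mathcal R\sigma^k,\mathcal RF$ at that point. For any test function $\varphi$, the sum $\varphi(t,y,w)+\varphi(t,\mathcal Ry,\mathcal Rw)$ is admissible for the specular problem. The resulting identity is the weak formulation of the extended equation across $\{y_1=0\}$. We apply Theorem \ref{t:holder} with $\Omega=\R^d$ in finitely many small cylinders.
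\end{proof}

\section{Infinite order of vanishing at incoming points}

In Lemma \ref{l:step}, we created a thin set by subtracting the earlier values of the solution. At a point of $\gamma_-$, the domain itself is thin, and Corollary \ref{c:thin} applies directly.

\begin{proof}[Proof of Theorem \ref{t:flat}]
It is enough to consider $p\geq2$ and integer $m$. Let $f$ first be a normalized solution with $g=0$, and let $r\leq1/10$. The functions $u_\pm=(\pm f)_+\one_{x\in\Omega}\one_{t<\tau}$ are subsolutions in $Q_r(z^1)\subset Q_{3/4}(z^0)$. Let $V$ be the set of $z\in Q_1$ such that $z^1\circ D_rz\in\{x\in\Omega\}$. For $z\in V$, condition \eqref{e:kappa} at $x^1$ says that
\[
r^3x\cdot n+r^2|t|\,|v^1\cdot n|\leq\kappa r^4(1+|v^1|)^2.
\]
Consequently,
\[
|V|\leq C\,\frac{1+\kappa(1+|v^1|)^2}{|v^1\cdot n|}\,r.
\]
Corollary \ref{c:thin}, applied to $u_\pm^{p/2}$ after rescaling, and Lemma \ref{l:bound} give
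\[
\E\sup_{\HH_{r/2}(z^1)\cap\{t<\tau\}}|f|^p\leq Cr^m.
\]
For a general solution with $g=0$ and $S=0$, we use Lemma \ref{l:lift} with $\tilde f=e^{y_1}f$ and apply this bound at radius $4r$. The supremum of $|f|$ over $\HH_r(z^1)$ is at most a constant times that of $|\tilde f|$ over the lifted set of radius $2r$. This proves the estimate in the theorem.

For the last statement, let $\Sigma$ be a compact subset of $\gamma_-\cap Q_{1/2}(z^0)$. The estimate is uniform for $z^1\in\gamma_-$ near $\Sigma$. For small dyadic $r$, take a $c_*r^3$-net of $\Sigma$ with at most $Cr^{-6d-3}$ points, and move each point forward in time by $2c_*r^3$, stopping at $t^0$. The new points still belong to $\gamma_-\cap Q_{1/2}(z^0)$. If $c_*$ is small, depending on $v^0$, the cylinders of radius $r$ centered at them cover the $c_*r^3$-neighborhood of $\Sigma$ in $\{t\leq t^0\}$.

Given $l\in\mathbb N$, use the estimate with $p=2$ and $m=2l+6d+4$. The probability that $Y_0\leq N$ and that $|f|$ exceeds $r^l$ somewhere in this neighborhood is at most $CN^2r$. By the Borel-Cantelli lemma, almost surely on $\{Y_0\leq N\}$,
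\[
|f(z)|=O\big(\operatorname{dist}(z,\Sigma)^{l/3}\big)\qquad\text{as }z\to\Sigma.
\]
We finish by letting $l$ and $N$ run through the integers, and $\Sigma$ through a countable exhaustion of $\gamma_-\cap Q_{1/2}(z^0)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASV} A. Agresti, M. Sauerbrey and M. Veraar. A stochastic flow approach to De Giorgi--Nash--Moser estimates for SPDEs with smooth transport noise. arXiv:2511.12692.

\bibitem{DG1} K. Dareiotis and M. Gerencs\'er. On the boundedness of solutions of SPDEs. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 3, 2015.

\bibitem{DG2} K. Dareiotis and M. Gerencs\'er. Local $L_\infty$-estimates, weak Harnack inequality, and stochastic continuity of solutions of SPDEs. \emph{J. Differential Equations} 262, 2017.

\bibitem{Du} K. Du. Schauder estimates and classical solutions of the Dirichlet problem for stochastic parabolic equations. arXiv:2604.17973.

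\bibitem{GS} S. Geiss and M. Scheutzow. Sharpness of Lenglart's domination inequality and a sharp monotone version. \emph{Electron. Commun. Probab.} 26, 2021.

\bibitem{G} M. Gerencs\'er. Boundary regularity of stochastic PDEs. \emph{Ann. Probab.} 47, 2019.

\bibitem{GIMV} F. Golse, C. Imbert, C. Mouhot and A. Vasseur. Harnack inequality for kinetic Fokker-Planck equations with rough coefficients and application to the Landau equation. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 19, 2019.

\bibitem{GI} J. Guerand and C. Imbert. Log-transform and the weak Harnack inequality for kinetic Fokker-Planck equations. \emph{J. Inst. Math. Jussieu} 22, 2023.

\bibitem{GHJO} Y. Guo, H. J. Hwang, J. W. Jang and Z. Ouyang. The Landau equation with the specular reflection boundary condition. \emph{Arch. Ration. Mech. Anal.} 236, 2020.

\bibitem{HWW} E. P. Hsu, Y. Wang and Z. Wang. Stochastic De Giorgi iteration and regularity of stochastic partial differential equations. \emph{Ann. Probab.} 45, 2017.

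\bibitem{KW1} K. Kim and M. Weidner. Sharp regularity near the grazing set for kinetic Fokker-Planck equations. arXiv:2603.04121.

\bibitem{KW2} K. Kim and M. Weidner. Kinetic Fokker-Planck equations with Maxwell boundary conditions. arXiv:2607.20076.

\bibitem{K} N. V. Krylov. Brownian trajectory is a regular lateral boundary for the heat equation. \emph{SIAM J. Math. Anal.} 34, 2003.

\bibitem{PPe} A. Pascucci and A. Pesce. On stochastic Langevin and Fokker-Planck equations: the two-dimensional case. \emph{J. Differential Equations} 310, 2022.

\bibitem{PP} A. Pascucci and S. Polidoro. The Moser's iterative method for a class of ultraparabolic equations. \emph{Commun. Contemp. Math.} 6, 2004.

\bibitem{PSS} S. Punshon-Smith and S. Smith. On the Boltzmann equation with stochastic kinetic transport: global existence of renormalized martingale solutions. \emph{Arch. Ration. Mech. Anal.} 229, 2018.

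\bibitem{RW} X. Ros-Oton and M. Weidner. Optimal regularity for kinetic Fokker-Planck equations in domains. arXiv:2505.11943.

\bibitem{S} L. Silvestre. H\"older estimates for kinetic Fokker-Planck equations up to the boundary. \emph{Ars Inven. Anal.}, Paper No. 6, 2022.

\bibitem{WZ} W. Wang and L. Zhang. The $C^\alpha$ regularity of a class of non-homogeneous ultraparabolic equations. \emph{Sci. China Ser. A} 52, 2009.

\bibitem{ZZ} X. Zhang and X. Zhang. Cauchy problem of stochastic kinetic equations. \emph{Ann. Appl. Probab.} 34, 2024.

\bibitem{Z} Y. Zhu. Regularity of kinetic Fokker-Planck equations in bounded domains. \emph{Ann. H. Lebesgue} 7, 2024.

\end{thebibliography}

\end{document}
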